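\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Hcal}{\mathcal{H}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\Lcal}{\mathcal{L}}
\newcommand{\Ncal}{\mathcal{N}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\Sign}{\mathcal{S}\textup{ign}}
\newcommand{\et}{\textup{\'et}}
\newcommand{\Nash}{\textup{Nash}}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sper}{Sper}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\lk}{lk}

\numberwithin{equation}{section}
\swapnumbers
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{definition}[equation]{Definition}
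\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}

\begin{document}

\title[Higher signatures in a logarithmic range]{From sums of squares to higher signatures in a logarithmic range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth quasi-projective real variety of dimension $d$. The signature map from $H^p(X,\I^n)$ to $H^p(X(\R),\Z)$ is known to be bijective for $n>d$ and surjective for $n=d$. When $X(\R)$ is compact and $p<d$, we prove that it is surjective as soon as $n\geq p+3+\log_2(d-p)$, and that this range is optimal up to an additive constant of $2$. For every $n\geq p$ its kernel and cokernel are then killed by a power of $2$ that is at most $12(d-p)+4$. This answers questions of Benoist and Lerbet in all dimensions $d\geq 7$. The main step replaces Pfister's exponential bound on sums of squares by a linear one: a non-real function field in $d$ variables over $\R$ has level at most $3d+1$, and a non-negative real polynomial in $d$ variables is a sum of $6d+2$ squares of rational functions.
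\end{abstract}

\maketitle

\section{Introduction}
Let $X$ be a smooth quasi-projective variety of pure dimension $d$ over $\R$, and let $\Lcal$ be a line bundle on $X$. Write $\I^n(\Lcal)$ for the $n$-th power of the fundamental ideal in the Witt sheaf $\W$, twisted by $\Lcal$, and $\Z(\Lcal)$ for the orientation system of the real line bundle $\Lcal(\R)$. The signature of a quadratic form, divided by $2^n$, gives a homomorphism
\begin{equation}\label{eqn:Sign}
\Sign: H^p_{Zar}(X,\I^n(\Lcal))\longrightarrow H^p_{sing}(X(\R),\Z(\Lcal)).
\end{equation}
Jeremy Jacobson proved that \eqref{eqn:Sign} is an isomorphism when $n\geq d+1$ (\cite[Theorem 1.1]{Jac14}, \cite{Jac17}; see \cite[Theorem 3.12]{HWXZ} for the twist). His theorem is an integral form of one due to Colliot-Th\'el\`ene and Parimala \cite{CTP}. It implies formally that for $n\leq d$ the kernel and the cokernel are killed by $2^{d+1-n}$.

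Olivier Benoist and Samuel Lerbet recently showed that \eqref{eqn:Sign} is still surjective for $n=d$, so that the cokernel is killed by $2^{d-n}$ \cite[Theorem 1.5]{BL}. This had been conjectured in \cite{Lerbet}. The exponent is attained by varieties whose real locus is not compact \cite{Hennig}, \cite[Theorem 1.6]{BL}. Benoist and Lerbet attain it with projective varieties when $d-p\leq 4$, and they ask whether this can be done in higher dimensions.

We show that when $X(\R)$ is compact, the correct range is logarithmic in $d-p$ and the correct exponent is linear. For $m\geq 0$, let $\lambda(m)$ be the least integer with
$$2^{\lambda(m)}\geq 3m+2,$$
so that $2^{\lambda(m)}\leq 6m+2$. The following theorem is proved in Section \ref{sec:Main}.

\begin{theorem}\label{thm:A}
Suppose that $X(\R)$ is compact. Let $0\leq p\leq d$ and $n\geq p$.
\begin{enumerate}[(i)]
\item If $p<d$ and $2^{n-p-1}\geq 3(d-p)-1$, then \eqref{eqn:Sign} is surjective.
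\item The kernel and the cokernel of \eqref{eqn:Sign} are killed by $2^{\lambda(d-p)+1}$, an integer which is at most $12(d-p)+4$.
\end{enumerate}
\end{theorem}

Both statements have the right order of magnitude (see Section \ref{sec:Sharp}).

\begin{theorem}\label{thm:B}
Let $0\leq p<d$.
\begin{enumerate}[(i)]
\item There is a smooth projective real variety of dimension $d$ on which \eqref{eqn:Sign}, with $\Lcal$ trivial, fails to be surjective for every $n\geq p$ such that $2^{n-p-1}<d-p$.
\item There is a smooth projective real variety of dimension $d$ on which the kernel of \eqref{eqn:Sign}, with $\Lcal$ trivial and $n=p$, contains an element of order at least $d-p+2$.
\end{enumerate}
\end{theorem}

Thus the least $n\geq p$ for which \eqref{eqn:Sign} is surjective on all smooth projective varieties of dimension $d$ equals $p+\lceil\log_2(d-p)\rceil+c$ with $c\in\{1,2,3\}$. We do not determine $c$.

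Since $2^{d-2}\geq 3d-1$ for $d\geq 7$, the case $p=0$ of Theorem \ref{thm:A} has the following consequence.

\begin{corollary}\label{cor:BL}
Let $X$ be smooth and projective of dimension $d\geq 7$. Then $H^0_{Zar}(X,\I^{d-1})\to H^0_{sing}(X(\R),\Z)$ is surjective. In particular, unramified mod $2$ cohomology classes of degree $d-1$ take arbitrary values on the connected components of $X(\R)$, and the cokernel of the signature on the unramified Witt group is killed by $2^{d-1}$.
\end{corollary}

So \cite[Questions 1.4 and 1.8]{BL} have negative answers for all $d\geq 7$. The smaller dimensions in those questions are not settled here.

The link with sums of squares is easiest to see when $p=0$. By the Stone--Weierstrass theorem there is a rational function $h$, with no real zeros or poles, that has prescribed signs on the components of $X(\R)$. The form $\langle 1,h\rangle$ is ramified only along divisors with non-real function fields. Hence $2^\ell\times\langle 1,h\rangle$ is unramified once $2^\ell$ kills the Witt groups of those fields.

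Recall that the \emph{level} of a non-real field is the least number of squares with sum $-1$. Albrecht Pfister proved that a non-real field of transcendence degree $d$ over $\R$ has level at most $2^d$, and that in a real one every sum of squares is a sum of $2^d$ squares \cite{Pfister}. Improvements under geometric hypotheses were found by Benoist \cite{Benoist} and by Benoist and Wittenberg \cite{BW}. In Section \ref{sec:Torsion} we prove a linear bound that needs no such hypothesis.

\begin{theorem}\label{thm:C}
Let $F$ be a finitely generated field of transcendence degree $d$ over $\R$. Then:
\begin{enumerate}[(i)]
\item if $F$ is not formally real, its level is at most $2^{\lambda(d)-1}\leq 3d+1$;
\item every sum of squares in $F$ is a sum of $2^{\lambda(d)}$ squares;
\item the torsion subgroup of $W(F)$ is killed by $2^{\lambda(d)}$.
\end{enumerate}
\end{theorem}

Together with Artin's solution of Hilbert's seventeenth problem, this gives the next corollary. At least $d+2$ squares are needed in general when $d\geq 2$ \cite{CEP}, \cite[Chapter XI]{Lam}.

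\begin{corollary}
Every non-negative polynomial in $\R[x_1,\ldots,x_d]$ is a sum of at most $6d+2$ squares in $\R(x_1,\ldots,x_d)$.
\end{corollary}

To prove Theorem \ref{thm:C} we first allow coefficients that are Nash functions on a torus, which makes the problem topological. We then return to rational functions by a norm argument. Each use of that argument doubles the number of squares, but it also doubles the number of variables that can be treated. Descent of forms from Nash functions goes back to Louis Mah\'e's work on the global signature \cite{Mahe}. To pass from Theorem \ref{thm:C} to Theorem \ref{thm:A} in all degrees, we use the Nash constructible filtration of McCrory and Parusi\'nski \cite{MP11}. Both steps rely on polynomial approximation, so we work over $\R$ and not over an arbitrary real closed field.

\section{Quadratic forms and the total signature}\label{sec:Forms}
This section collects the known results on quadratic forms that we use. All fields contain $\R$.

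\subsection{Similarity factors}
For a quadratic form $q$ over a field $E$, we write $m\times q$ for the orthogonal sum of $m$ copies of $q$, and $G(q)=\{a\in E^{*}: aq\simeq q\}$ for its group of similarity factors. A hyperbolic form has $G(q)=E^{*}$. If $-1\in G(q)$, then $2\times q$ is hyperbolic. The following facts are classical \cite[Chapters VII, X and XI]{Lam}.

\begin{proposition}\label{prop:Classical}
Let $q$ be a quadratic form over a field $E$.
\begin{enumerate}[(i)]
\item \textup{(Pfister)} An isotropic Pfister form is hyperbolic. A non-zero sum of $2^i$ squares lies in $G(2^i\times q)$.
\item \textup{(Scharlau)} If $E'/E$ is finite, then $N_{E'/E}(G(q_{E'}))\subset G(q)$.
\item \textup{(Pfister)} If $E$ is formally real and every sum of squares in $E$ is a sum of $2^i$ squares, then $2^i$ kills the torsion in $W(E)$.
\end{enumerate}
\end{proposition}

\subsection{The total signature}
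Let $\Sper E$ be the space of orderings of $E$, and let $\sign:W(E)\to H^0(\Sper E,\Z)$ be the total signature.

\begin{proposition}\label{prop:Total}
Let $E$ be a field of transcendence degree $k$ over $\R$.
\begin{enumerate}[(i)]
\item The kernel of $\sign$ is the torsion subgroup of $W(E)$.
\item For $j\geq k+1$, the map $\sign: I^j(E)\to H^0(\Sper E,2^j\Z)$ is bijective.
\item For any $j\geq 0$, if the total signature of a form is divisible by $2^j$, then it is the total signature of an element of $I^j(E)$.
\end{enumerate}
\end{proposition}

Part $(i)$ is Pfister's local-global principle \cite[Chapter VIII]{Lam}. For $(ii)$ see \cite[Section 2]{Jac14}. Part $(iii)$ is Lam's conjecture, which Dickmann and Miraglia \cite{DM} deduced from \cite{OVV}.

\subsection{The Gersten complex}\label{subsect:Gersten}
For a point $x\in X$, let $\Lambda_x$ be the one-dimensional $k(x)$-vector space $\omega_{k(x)/\R}\otimes(\omega_X^{-1}\otimes\Lcal)(x)$. The cohomology of $\I^n(\Lcal)$ is computed by a complex with terms
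$$C^p(\I^n)=\bigoplus_{x\in X^{(p)}}I^{n-p}(k(x),\Lambda_x),$$
where $I^j=W$ for $j\leq 0$. Its differential $\mathrm{d}$ is built from second residues and transfers, and the complex is covariant for proper morphisms \cite{Fasel}.

Multiplication by $2=\langle 1,1\rangle$ maps $\I^n(\Lcal)$ to $\I^{n+1}(\Lcal)$ and commutes with $\Sign$. By Jacobson's theorem we may therefore identify \eqref{eqn:Sign} with
\begin{equation}\label{eqn:Stab}
2^N: H^p_{Zar}(X,\I^n(\Lcal))\longrightarrow H^p_{Zar}(X,\I^{n+N}(\Lcal))
\end{equation}
for any $N\geq 0$ with $n+N>d$.

\section{Nash functions and norms}\label{sec:Nash}

\subsection{Functions on a torus}
Let $\T^r=(S^1)^r$. This is the set of real points of the regular domain
$$A_r=\R[x_1,y_1,\ldots,x_r,y_r]/(x_1^2+y_1^2-1,\ldots,x_r^2+y_r^2-1).$$
Let $K_r$ be the fraction field of $A_r$. We call $a\in A_r$ \emph{positive} if $a(t)>0$ for every $t\in\T^r$.

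A \emph{Nash function} on $\T^r$ is a real analytic function with semialgebraic graph. Such functions form a domain which is algebraic over $A_r$ \cite[Chapter 8]{BCR}. Let $M_r$ be its fraction field. In particular $M_0=K_0=\R$.

For $s\leq r$, projection to the first $s$ factors gives inclusions $K_s\subset K_r$ and $M_s\subset M_r$. The extension $K_r/K_s$ is purely transcendental. So for every field $L$ between $K_s$ and $M_s$, the ring $K_r\otimes_{K_s}L$ is a field, equal to the compositum $LK_r$ inside $M_r$.

\subsection{Finite algebras over the torus}
Let $B$ be a finite $A_r$-algebra. We write $\Sigma(B)$ for the set of complex points $\phi:B\to\C$ of $\Spec B$ that lie above $\T^r$. It is a compact semialgebraic set, stable under complex conjugation, and $\Sigma(B)\to\T^r$ has finite fibres. We regard elements of $B$ as functions on $\Sigma(B)$.

\begin{lemma}\label{lem:Approx}
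Every continuous function $g:\Sigma(B)\to\C$ with $g(\overline{\phi})=\overline{g(\phi)}$ is a uniform limit of elements of $B$.
\end{lemma}
\begin{proof}
Fix $\epsilon>0$. For $t\in\T^r$, the Chinese remainder theorem gives $b_t\in B$ that agrees with $g$ on the fibre over $t$. By compactness of $\Sigma(B)$, we have $|b_t-g|<\epsilon$ over a neighbourhood of $t$. Choose finitely many of these neighbourhoods covering $\T^r$, and a subordinate partition of unity $(\psi_t)$. Then $|\sum\psi_tb_t-g|<\epsilon$ on $\Sigma(B)$. This inequality persists when the $\psi_t$ are replaced by sufficiently close elements of $A_r$, which exist by the Stone--Weierstrass theorem.
\end{proof}

The first paragraph of the next proof is the argument of Artin and Mazur \cite{AM}.

\begin{lemma}\label{lem:Norm}
Let $L$ be a finite extension of $K_r$ contained in $M_r$. There is $u\in L$ such that $-N_{L/K_r}(u)$ is a positive element of $A_r$.
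\end{lemma}
\begin{proof}
Let $B$ be the integral closure of $A_r$ in $L$. It is finite over $A_r$. Rings of convergent power series are integrally closed, so the elements of $B$ are analytic functions on $\T^r$. Evaluation at $t\in\T^r$ is thus a real point $e_t\in\Sigma(B)$ depending continuously on $t$. Taylor expansion at $t$ gives a retraction $\widehat{B}_{e_t}\to\widehat{A}_{r,t}$ of the natural map between the completed local rings. As $B$ is a normal algebra of finite type over $\R$, the ring $\widehat{B}_{e_t}$ is a domain of dimension $r$. The retraction is therefore an isomorphism, and $\Spec B\to\Spec A_r$ is \'etale at $e_t$.

An \'etale map is a local homeomorphism on complex points. So the compact set $\Sigma_0=\{e_t:t\in\T^r\}$ is also open in $\Sigma(B)$. By Lemma \ref{lem:Approx} there is $u\in B$ with $|u+1|<1/2$ on $\Sigma_0$ and $|u-1|<1/2$ on the rest of $\Sigma(B)$. Its norm lies in $A_r$, because $A_r$ is normal.

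For $t$ in a dense open subset of $\T^r$, the algebra $B$ is \'etale above $t$, and $N_{L/K_r}(u)(t)$ is the product of the values of $u$ at the $[L:K_r]$ points of the fibre. The value at $e_t$ is negative. The values at the other real points are positive, and the remaining values come in conjugate pairs. All have absolute value greater than $1/2$. Hence $N_{L/K_r}(u)(t)\leq -2^{-[L:K_r]}$ on a dense set, and by continuity on all of $\T^r$.
\end{proof}

\begin{lemma}\label{lem:Sqrt}
Let $B\supset A_r$ be a domain which is finite over $A_r$, with fraction field $F$. If $f\in B$ satisfies $|f-1|<1/2$ on $\Sigma(B)$, then $f$ is a square in $F\otimes_{K_r}L$ for some finite extension $L$ of $K_r$ in $M_r$.
\end{lemma}
\begin{proof}
The minimal polynomial $\chi$ of $f$ over $K_r$ lies in $A_r[Y]$, and $A_r[f]\simeq A_r[Y]/(\chi)$. By lying over, every root of the specialization $\chi_t\in\R[Y]$, for $t\in\T^r$, is a value of $f$ on $\Sigma(B)$. So there is a unique polynomial $R_t$ of degree less than $\deg\chi$ which satisfies $R_t^2\equiv Y\bmod\chi_t$ and has positive real part at the roots of $\chi_t$.

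This description shows that the coefficients of $R_t$ are real and semialgebraic in $t$. They are analytic in $t$ by Hermite's formula
$$R_t(Y)=\frac{1}{2\pi i}\int_{|\zeta-1|=3/4}\sqrt{\zeta}\;\frac{\chi_t(\zeta)-\chi_t(Y)}{(\zeta-Y)\chi_t(\zeta)}\,d\zeta.$$
Let $L\subset M_r$ be the field they generate over $K_r$. Then $R^2\equiv Y\bmod\chi$ in $L[Y]$, so $f=R(f)^2$ in $F\otimes_{K_r}L$.
\end{proof}

\subsection{Descent}
\begin{definition}
Let $E$ be a field containing $K_r$. A quadratic form over $E$ is \emph{$r$-hyperbolic} if there is a finite extension $L$ of $K_r$ in $M_r$ such that the form is hyperbolic over each of the fields of which $E\otimes_{K_r}L$ is the product.
\end{definition}

Note that a $0$-hyperbolic form is hyperbolic.

\begin{lemma}\label{lem:Descent}
Let $s\leq r$ and $i\geq 0$. Assume that every positive element of $A_r$ is a sum of $2^i$ squares in $M_sK_r$. Let $E\supset K_r$ be a field, and let $q$ be a form over $E$ of the shape $2^i\times q'$. If $q$ is $r$-hyperbolic, then $2\times q$ is $s$-hyperbolic.
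\end{lemma}
\begin{proof}
Let $L$ be as in the definition and write $E\otimes_{K_r}L=\prod_jE_j$. Take $u\in L$ as in Lemma \ref{lem:Norm}, and put $a=-N_{L/K_r}(u)$. The image $u_j$ of $u$ in $E_j$ is a similarity factor of the hyperbolic form $q_{E_j}$. By Proposition \ref{prop:Classical} $(ii)$,
$$-a=\prod_jN_{E_j/E}(u_j)\in G(q).$$

By assumption, $a$ is a sum of $2^i$ squares in $K_r\otimes_{K_s}L'$ for some finite extension $L'$ of $K_s$ in $M_s$. Every factor $E'$ of $E\otimes_{K_s}L'$ contains this field. So $a\in G(q_{E'})$ by Proposition \ref{prop:Classical} $(i)$. It follows that $-1\in G(q_{E'})$, and so $2\times q_{E'}$ is hyperbolic.
\end{proof}

\begin{proposition}\label{prop:Torus}
Let $i\geq 1$ and $s\leq r\leq s+2^{i-1}$. Every positive element of $A_r$ is a sum of $2^i$ squares in $M_sK_r$.
\end{proposition}
\begin{proof}
We argue by induction on $i$, for all $r$ and $s$ at once.

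Let $i=1$. If $r=s$, the square root of a positive element is a Nash function. Suppose that $r=s+1$, and let $a\in A_r$ be positive. For $t\in\T^s$, the function $a(t,\cdot)$ is a positive trigonometric polynomial in $z=x_r+\sqrt{-1}\,y_r$, of degree at most some $m$ independent of $t$. By the Fej\'er--Riesz theorem there is a unique $P_t\in\C[z]$ of degree at most $m$, with no zeros in the closed unit disc and with $P_t(0)>0$, such that $|P_t(z)|^2=a(t,z)$ for $|z|=1$.

This description shows that the coefficients of $P_t$ are semialgebraic in $t$. They are real analytic in $t$, since Schwarz's formula gives
$$P_t(z)=\exp\Bigl(\frac{1}{4\pi}\int_{|\zeta|=1}\frac{\zeta+z}{\zeta-z}\,\log a(t,\zeta)\,|d\zeta|\Bigr)\qquad\text{for }|z|<1.$$
So the real and imaginary parts of $P_t(z)$ are polynomials in $x_r,y_r$ with coefficients in $M_s$, and $a$ is the sum of their squares.

Now assume the statement for $i$. Let $s\leq r\leq s+2^i$, and let $a\in A_r$ be positive. Choose $r'$ between $s$ and $r$ with $r'-s\leq 2^{i-1}$ and $r-r'\leq 2^{i-1}$. By induction, $a$ is a sum of $2^i$ squares in $M_{r'}K_r$. So the form $q=2^i\times\langle 1,-a\rangle$ over $K_r$ is $r'$-hyperbolic.

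By induction again, the assumption of Lemma \ref{lem:Descent} holds for the pair $s\leq r'$. Hence $2^{i+1}\times\langle 1,-a\rangle$ is hyperbolic over $M_sK_r$. This means that $2^{i+1}\times\langle a\rangle\simeq 2^{i+1}\times\langle 1\rangle$ over that field, so $a$ is a sum of $2^{i+1}$ squares there.
\end{proof}

\section{Bounding torsion over a function field}\label{sec:Torsion}
This section proves Theorem \ref{thm:C}.

\subsection{A model without real points}
\begin{lemma}\label{lem:Model}
Let $F$ be a finitely generated field of transcendence degree $d\geq 1$ over $\R$ which is not formally real. Then $F$ is the fraction field of a domain $B\supset A_d$ which is finite over $A_d$ and has no real points.
\end{lemma}
\begin{proof}
A representation of $-1$ as a sum of squares in $F$ gives a rational map from any projective model of $F$ to an anisotropic real quadric. The closure of its graph is a model $D\subset\PP^N$ of $F$ with $D(\R)=\emptyset$.

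Let $V$ be the space of complex forms of degree $d$ on $\PP^N$. Call $(g_1,\ldots,g_d)\in V^d$ bad if these forms have infinitely many common zeros on $D_\C$. In that case let $j$ be the first index for which $D_\C\cap\{g_1=\cdots=g_j=0\}$ has dimension greater than $d-j$. Then $g_j$ vanishes on one of the finitely many positive-dimensional components of $D_\C\cap\{g_1=\cdots=g_{j-1}=0\}$. Any $d+1$ distinct points impose independent conditions on $V$. So the bad tuples have codimension at least $d+1$ in $V^d$.

Since $(\PP^1)^d$ has dimension $d$, a general choice of $d$ pencils $\{\mu_jg_j+\nu_jg_j'\}$ contains no bad tuple for any $([\mu_j:\nu_j])_j\in\PP^1(\C)^d$. Real points are Zariski dense in $V^{2d}$, so we may take the pencils to be real. They define a rational map from $D$ to $(\PP^1)^d$. Let $D'$ be the closure of its graph.

The projection $D'\to(\PP^1)^d$ is proper with finite fibres, hence finite, and it is surjective because $\dim D'=d$. The variety $D'$ maps birationally to $D$, so it has function field $F$ and no real points. Finally $\Spec A_d$ is isomorphic to an open subscheme of $(\PP^1)^d$, and we let $\Spec B$ be its inverse image in $D'$.
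\end{proof}

\begin{lemma}\label{lem:Sphere}
With $B$ as in Lemma \ref{lem:Model}, there are $s_0,\ldots,s_d\in B$ such that $f=-(s_0^2+\cdots+s_d^2)$ satisfies $|f-1|<1/2$ on $\Sigma(B)$.
\end{lemma}
\begin{proof}
Choose $N\geq d+1$ generators of the $\R$-algebra $B$. Their imaginary parts define a continuous semialgebraic map $v:\Sigma(B)\to\R^N$ with $v(\overline{\phi})=-v(\phi)$. It has no zeros, because $B$ has no real points.

The union of the lines spanned by the values of $v$ has dimension at most $d+1$. If $N>d+1$, we may therefore project along some line without creating a zero. Repeating this and normalizing, we obtain a continuous map $(v_0,\ldots,v_d):\Sigma(B)\to S^d$ which changes sign under conjugation.

Lemma \ref{lem:Approx} applies to each function $\sqrt{-1}\,v_j$, and the squares of these functions add up to $-1$. Take $s_j\in B$ sufficiently close to $\sqrt{-1}\,v_j$.
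\end{proof}

\subsection{Proof of Theorem \ref{thm:C}}
Put $\ell=\lambda(d)$. Suppose first that $F$ is not formally real. We claim that $2^\ell\times\langle 1\rangle$ is hyperbolic over $F$. This is clear for $d=0$, so let $d\geq 1$, and take $B$ and $f$ from Lemmas \ref{lem:Model} and \ref{lem:Sphere}.

Write $2d=\sum_{i\in J}2^i$ in base $2$, so that $J\subset\{1,\ldots,\ell-1\}$. Let $J'$ be the complement of $J$ in $\{0,\ldots,\ell-1\}$. Then
$$\sum_{i\in J'}2^i=2^\ell-1-2d\geq d+1.$$
We may therefore group the $d+1$ squares in $-f$ so as to write $-f=\sum_{i\in J'}b_i'$, where $b_i'$ is a sum of $2^i$ squares in $F$. Put $b_i=b_i'$ if $b_i'\neq 0$, and $b_i=1$ otherwise. For $0\leq k\leq\ell$, define a Pfister form over $F$ and an integer by
$$\pi_k=2^k\times\bigotimes_{i\in J',\ i\geq k}\langle 1,b_i\rangle,\qquad r_k=d-\sum_{i\in J,\ i<k}2^{i-1}.$$
We show by induction on $k$ that $\pi_k$ is $r_k$-hyperbolic.

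The diagonal form with entries $1$ and $(b_i)_{i\in J'}$ is a subform of $\pi_0$. As $f\neq 0$, this subform is isotropic over every extension of $F$ in which $f$ is a square, and then $\pi_0$ is hyperbolic there. By Lemma \ref{lem:Sqrt}, $\pi_0$ is $d$-hyperbolic. This is the case $k=0$.

Suppose the assertion holds for some $k<\ell$. If $k\in J'$, then $r_{k+1}=r_k$. Moreover $2^k\times\langle 1,b_k\rangle\simeq 2^{k+1}\times\langle 1\rangle$ by Proposition \ref{prop:Classical} $(i)$, so $\pi_{k+1}\simeq\pi_k$. If instead $k\in J$, then $k\geq 1$, $r_{k+1}=r_k-2^{k-1}$ and $\pi_{k+1}=2\times\pi_k$. By Proposition \ref{prop:Torus}, Lemma \ref{lem:Descent} applies with $i=k$, $r=r_k$ and $s=r_{k+1}$. In both cases $\pi_{k+1}$ is $r_{k+1}$-hyperbolic.

Since $r_\ell=0$ and $\pi_\ell=2^\ell\times\langle 1\rangle$, the claim follows. It gives $(iii)$, and also $(ii)$ because a hyperbolic form is universal. It shows that the level is less than $2^\ell$. The level is a power of $2$, so $(i)$ holds as well.

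Now suppose that $F$ is formally real, and let $g\neq 0$ be a sum of squares. The quadratic extension $F(\sqrt{-g})$ is not formally real, so $2^\ell\times\langle 1\rangle$ is hyperbolic over it. The element $g$ is the norm of $\sqrt{-g}$. By Proposition \ref{prop:Classical} $(ii)$ it is a similarity factor of $2^\ell\times\langle 1\rangle$, hence a sum of $2^\ell$ squares. This proves $(ii)$, and $(iii)$ follows from Proposition \ref{prop:Classical} $(iii)$.\qed

\section{Chains and residues}\label{sec:Chains}
In this section and the next, $X$ and $\Lcal$ are as in the introduction and $X(\R)$ is compact. As $X$ is quasi-projective, $X(\R)$ is a compact nonsingular real algebraic set.

\subsection{Constructible functions}
Let $Z$ be a compact real algebraic set. A function $\varphi:Z\to\Z$ is \emph{constructible} if it takes finitely many values, each on a semialgebraic set. The push-forward $g_*\varphi$ along a regular map $g$ is the integral of $\varphi$ over the fibres with respect to the Euler characteristic. Over a finite fibre this is the sum of the values. The \emph{link} $\lk\varphi$ assigns to $z\in Z$ the Euler integral of $\varphi$ over a small sphere centred at $z$.

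A function is \emph{Nash constructible} if it is an integral linear combination of functions $g_*\mathbf{1}_{Z''}$, where $g:Z'\to Z$ is a regular map from a compact real algebraic set and $Z''$ is a connected component of $Z'$. It is \emph{algebraically constructible} if it is an integral linear combination of functions $g_*\mathbf{1}_{Z'}$. We use the following results.

\begin{enumerate}[(a)]
\item The functions of each class form a ring, and each class is stable under pull-back and push-forward by regular maps of compact real algebraic sets \cite{MP97}.
\item If $\varphi$ is Nash constructible, then so is $\frac12\lk\varphi$ \cite{MP97}.
\item The algebraically constructible functions are exactly the sums of signs of polynomials \cite{PS}.
\end{enumerate}

For a component $Z''$ of $Z'$, the Stone--Weierstrass theorem gives a polynomial $h$ with $2\cdot\mathbf{1}_{Z''}=1+\sgn h$. By (a) and (c) we obtain:

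\begin{enumerate}[(a)]
\setcounter{enumi}{3}
\item If $\varphi$ is Nash constructible, then $2\varphi$ is a sum of signs of polynomials.
\end{enumerate}

Let $\overline{S}_\bullet(Z)$ be the complex of semialgebraic chains with coefficients in $\Z/2$. A $k$-chain is a semialgebraic subset of dimension at most $k$, taken up to subsets of smaller dimension. For $q\in\Z$ define $\Ncal_q\overline{S}_k(Z)$ as follows. It is zero if $k+q<0$. Otherwise it consists of the $k$-chains that agree, outside a set of dimension less than $k$, with a set
$$\{z:\varphi(z)\not\equiv 0\bmod 2^{k+q+1}\},$$
where $\varphi$ is Nash constructible and is divisible by $2^{k+q}$ outside a set of dimension less than $k$.

McCrory and Parusi\'nski prove that this filtration represents the weight complex of $Z$ \cite[Section 3]{MP11}. For $Z$ compact and nonsingular, the weight complex is given by the canonical filtration \cite[Section 1]{MP11}. We need their result in the following form.

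\begin{theorem}[McCrory--Parusi\'nski]\label{thm:MP}
Let $Z$ be a compact nonsingular real algebraic set. Then $\Ncal_q\overline{S}_\bullet(Z)$ is a subcomplex of $\overline{S}_\bullet(Z)$, and the inclusion induces an isomorphism on $H_k$ for all $k\geq -q$.
\end{theorem}

\subsection{The chain of a quadratic form}
The description of the Gersten complex by chains that we now give is in the spirit of \cite{Pennaneach}.

Let $S^p$ be the group of semialgebraic chains of dimension $d-p$ on $X(\R)$ with coefficients in $\Z(\omega_X^{-1}\otimes\Lcal)$, and let $\partial:S^p\to S^{p+1}$ be the boundary. These groups are torsion free, and $S^p/2=\overline{S}_{d-p}(X(\R))$.

Let $x\in X^{(p)}$ have closure $V$. A non-zero $\Omega\in\Lambda_x$ orients $V(\R)$, with these coefficients, outside a subset of dimension less than $d-p$. For a constructible function $\varphi$ on $V(\R)$, let $\varphi[\Omega]\in S^p$ be the chain that has multiplicity $\varphi$ for this orientation. We have $\varphi[g\Omega]=(\varphi\sgn g)[\Omega]$ for $g\in k(x)^{*}$.

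Constructible functions on $V(\R)$, modulo those supported in dimension less than $d-p$, form the group $H^0(\Sper k(x),\Z)$ \cite[Chapter 7]{BCR}. So a choice of $\Omega_x\in\Lambda_x\setminus\{0\}$ for each $x$ gives
$$S^p\simeq\bigoplus_{x\in X^{(p)}}H^0(\Sper k(x),\Z).$$
Let $S^p_{\Nash}\subset S^p$ consist of the chains $\sum\varphi_x[\Omega_x]$ in which every $\varphi_x$ can be taken to be Nash constructible. By (a) and (c), this subgroup does not depend on the $\Omega_x$. Define
$$\ch:C^p(\W)\longrightarrow S^p,\qquad q\otimes\Omega\longmapsto(\sign q)[\Omega].$$
Its kernel is the torsion subgroup, by Proposition \ref{prop:Total} $(i)$. By (c) and (d),
\begin{equation}\label{eqn:Sandwich}
2S^p_{\Nash}\subset\ch(C^p(\W))\subset S^p_{\Nash}.
\end{equation}

\begin{lemma}\label{lem:Boundary}
With suitable sign conventions, $\partial\circ\ch=2\ch\circ\,\mathrm{d}$. Moreover, $\partial S^p_{\Nash}\subset 2S^{p+1}_{\Nash}$.
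\end{lemma}
\begin{proof}
Let $V$ be an irreducible closed subvariety of dimension $k=d-p\geq 1$, and let $g:\widetilde{V}\to V$ be a projective resolution of singularities. Then $\widetilde{V}(\R)$ is compact. A chain $\varphi[\Omega]$ on $V(\R)$ is the push-forward of the chain on $\widetilde{V}(\R)$ given by the same data. So its boundary can be computed on $\widetilde{V}(\R)$, where it is a sum of contributions from finitely many prime divisors $E$.

Fix $E$, and let $t$ be a uniformizer along $E$ which is regular on $\widetilde{V}(\R)$. After multiplying $\varphi$ by the sign of a polynomial, we may assume that $\Omega=dt\wedge\Omega'$ is a generator at the generic point of $E$. The contribution of $E$ is then
$$(\varphi_+-\varphi_-)[\Omega'|_E],$$
where $\varphi_\pm$ is the value of $\varphi$ on the side $\pm t>0$ of a general point of $E(\R)$.

If $\dim g(E)<k-1$, this contribution pushes forward to zero. Otherwise write $\Omega'|_E=h\,g^{*}\Omega''$, with $\Omega''$ defined on $g(E)$ and $h\in\R(E)^{*}$. The push-forward of a chain $\psi[\Omega'|_E]$ is then $g_*(\psi\sgn h)[\Omega'']$.

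For the first assertion, take $\varphi=\sign\langle ut^b\rangle$, where $u$ is a unit along $E$ and $b\in\{0,1\}$. Then $\varphi_+-\varphi_-$ is $0$ if $b=0$ and $2\sgn\overline{u}$ if $b=1$. This is twice the signature of the second residue, as in \cite[Section 3]{Jac14}. The signature of a trace transfer is the sum of the signatures at the orderings above the given one. Hence the push-forward of chains corresponds to the transfer that appears in $\mathrm{d}$.

For the second assertion, let $\varphi$ be Nash constructible. A small sphere around a general point of $E(\R)$ is cut by $t=0$ into two open cells of dimension $k-1$. At such a point we thus have
$$\lk(\varphi\sgn t)=(-1)^{k-1}(\varphi_+-\varphi_-).$$
By (b), $\varphi_+-\varphi_-$ is generically twice a Nash constructible function. By (a), this property survives the push-forward.
\end{proof}

It follows that the maps
$$\sigma_n=2^{p-n}\ch:C^p(\I^n)\longrightarrow S^p$$
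form a morphism of complexes, and that $\sigma_{n+1}(2z)=\sigma_n(z)$. By Proposition \ref{prop:Total} $(ii)$, $\sigma_n$ is an isomorphism of complexes when $n>d$. In view of \eqref{eqn:Stab}, we may identify \eqref{eqn:Sign} with the map
\begin{equation}\label{eqn:sigma}
\sigma_n:H^p(C^\bullet(\I^n))\longrightarrow H^p(S^\bullet).
\end{equation}

\subsection{An integral filtration}
For $n\in\Z$ put
$$\F^p_n=S^p\cap 2^{p-n}S^p_{\Nash}\subset S^p\otimes\Q.$$
By Lemma \ref{lem:Boundary}, $\F^\bullet_n$ is a subcomplex of $S^\bullet$. By \eqref{eqn:Sandwich}, it contains the image of $\sigma_n$.

\begin{proposition}\label{prop:Purity}
The map $H^p(\F^\bullet_n)\to H^p(S^\bullet)$ is bijective for $p\leq n$.
\end{proposition}
\begin{proof}
It suffices to show that $H^p(S^\bullet/\F^\bullet_n)=0$ for all $p\leq n$. For $n>d$ this holds because $\F^\bullet_n=S^\bullet$. We proceed by descending induction on $n$.

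By the definitions, $\F^p_n\cap 2S^p=2\F^p_{n+1}$, and the image of $\F^p_n$ in $S^p/2$ is $\Ncal_{n-d}\overline{S}_{d-p}$. So there is an exact sequence of complexes
$$0\longrightarrow S^\bullet/\F^\bullet_{n+1}\stackrel{2}{\longrightarrow}S^\bullet/\F^\bullet_n\longrightarrow\overline{S}_{d-\bullet}/\Ncal_{n-d}\overline{S}_{d-\bullet}\longrightarrow 0.$$
By Theorem \ref{thm:MP}, the inclusion of $\Ncal_{n-d}\overline{S}_{d-\bullet}$ in $\overline{S}_{d-\bullet}$ is bijective on cohomology in degrees $p\leq n$. This subcomplex is zero in degree $n+1$. Hence the complex on the right has no cohomology in degrees $p\leq n$. By induction neither has the complex on the left, and the result follows.
\end{proof}

\section{The range of the higher signatures}\label{sec:Main}
We prove Theorem \ref{thm:A}, working with the map \eqref{eqn:sigma}.

\subsection{The cokernel}
By Proposition \ref{prop:Purity}, any class in $H^p(S^\bullet)$ is represented by a cycle $c\in\F^p_p=S^p_{\Nash}$. By \eqref{eqn:Sandwich} we have $2c=\ch(z)$ for some $z\in C^p(\W)$. The signatures of $z$ are even, so we may take $z\in C^p(\I^{p+1})$. Lemma \ref{lem:Boundary} gives $\ch(\mathrm{d}z)=0$, so $\mathrm{d}z$ is torsion.

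Put $\ell=\lambda(d-p-1)$ if $p<d$, and $\ell=0$ if $p=d$. The components of $\mathrm{d}z$ lie over fields of transcendence degree $d-p-1$, and there are none if $p=d$. By Theorem \ref{thm:C} $(iii)$, $2^\ell\,\mathrm{d}z=0$.

For every $n\geq p+1+\ell$, the element $2^{n-p-1}z$ is therefore a cocycle in $C^p(\I^n)$, and its image under $\sigma_n$ is $c$. When $p<d$, the inequality $n\geq p+1+\ell$ is equivalent to $2^{n-p-1}\geq 3(d-p)-1$. This proves part $(i)$.

If $p\leq n\leq p+1+\ell$, the cocycle $2^\ell z$ lies in $C^p(\I^n)$, and its image under $\sigma_n$ is $2^{p+1+\ell-n}c$. So for all $n\geq p$ the cokernel is killed by $2^{\ell+1}$, which divides $2^{\lambda(d-p)+1}$.

\subsection{The kernel}
Let $z\in C^p(\I^n)$ be a cocycle such that $\sigma_n(z)$ is a boundary in $S^\bullet$. Since $n\geq p$, Proposition \ref{prop:Purity} gives $w\in\F^{p-1}_n$ with $\partial w=\sigma_n(z)$. (If $p=0$, then $w=0$.)

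We have $2^{n-p+1}w\in S^{p-1}_{\Nash}$. By \eqref{eqn:Sandwich} there is $y\in C^{p-1}(\W)$ with $\ch(y)=2^{n-p+2}w$. By Proposition \ref{prop:Total} $(iii)$ we may choose $y\in C^{p-1}(\I^{n+1})$. Lemma \ref{lem:Boundary} now yields
$$2\ch(\mathrm{d}y)=2^{n-p+2}\,\partial w=4\ch(z).$$
So $2z-\mathrm{d}y$ is torsion. Its components lie over fields of transcendence degree $d-p$, and Theorem \ref{thm:C} $(iii)$ gives
$$2^{\lambda(d-p)+1}z=\mathrm{d}\bigl(2^{\lambda(d-p)}y\bigr).$$
The right-hand side is a coboundary in $C^\bullet(\I^n)$. This proves part $(ii)$.\qed

\section{Sharpness of the bounds}\label{sec:Sharp}

\subsection{From unramified classes to \'etale classes}
Let $\Hcal^n\simeq\I^n/\I^{n+1}$ be the Zariski sheaf associated with $U\mapsto H^n_{\et}(U,\Z/2)$. A section of $\Hcal^n$ has a value in $H^n_{\et}(\R,\Z/2)=\Z/2$ at each real point. For the image of a section of $\I^n$, this value is $\Sign$ modulo $2$.

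The next proposition extends to all degrees the comparison of unramified and \'etale classes made in \cite{BL} for $n\leq 3$. The use of Milnor operations follows \cite{Voe2} and \cite{OVV}.

\begin{proposition}\label{prop:Milnor}
Let $Y$ be a smooth real variety, let $y_0,y_1\in Y(\R)$, and let $n\geq 1$. If some $\xi\in H^0_{Zar}(Y,\Hcal^n)$ takes different values at $y_0$ and $y_1$, then so does some class in $H^{2^{n-1}}_{\et}(Y,\Z/2)$.
\end{proposition}
\begin{proof}
For $n=1$ the two groups coincide, so let $n\geq 2$. Write $H^{a,b}$ for motivic cohomology with coefficients in $\Z/2$. We use the following results of Voevodsky \cite{Voe1,Voe2}; see also \cite[Theorem 1.3]{Totaro}.

The coefficient ring is $H^{*,*}(\R)=\Z/2[\rho,\tau]$, with $\rho\in H^{1,1}$ and $\tau\in H^{0,1}$. We have $H^{a,b}(Y)=0$ for $a>2b$. There is an exact triangle
\begin{equation}\label{eqn:Triangle}
\Z/2(n-1)\stackrel{\tau}{\longrightarrow}\Z/2(n)\longrightarrow\Hcal^n[-n].
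\end{equation}
The Milnor operation $Q_i$ is a stable operation of bidegree $(2^{i+1}-1,2^i-1)$, and it satisfies
\begin{equation}\label{eqn:Qi}
Q_i(\tau^{2^i}x)=\tau^{2^i}Q_i(x)+\rho^{2^{i+1}-1}x.
\end{equation}

To check \eqref{eqn:Qi}, recall from \cite[Sections 12 and 13]{Voe1} that $Q_i(x)$ is the coefficient of $\tau_i$ in the coaction of the dual Steenrod algebra on $x$, and that this coaction is multiplicative. Work modulo the generators $\xi_j$ with $j\geq 1$ and $\tau_j$ with $j>i$. Then $\tau_j^2=\rho\tau_{j+1}$ for $j<i$, and $\tau_i^2=0$. The coaction sends $\tau$ to $\tau+\rho\tau_0$, so it sends $\tau^{2^i}$ to $\tau^{2^i}+\rho^{2^{i+1}-1}\tau_i$. This gives the formula.

Let $P=\{y_0,y_1\}$. Let $e\in H^{0,0}(P)$ be the indicator function of $y_1$, and let $\delta\in H^{1,0}(Y,P)$ be its coboundary. For degree reasons $Q_i(\rho^ae)=0$, so $Q_i(\rho^a\delta)=0$ for all $a$ and $i$.

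After adding a constant class to $\xi$, we may assume that $\xi|_P$ is the image of $\rho^ne$. Then $\rho^n\delta$ maps to zero in $H^1(Y,P;\Hcal^n)$. By \eqref{eqn:Triangle}, $\rho^n\delta=\tau\eta_0$ for some $\eta_0\in H^{n+1,n-1}(Y,P)$. Put $\eta_{i+1}=Q_i(\eta_i)$ and $a_i=n+2^{i+1}-i-2$. We claim that
$$\tau^{2^i}\eta_i=\rho^{a_i}\delta.$$
This holds for $i=0$. If it holds for $i$, then applying $Q_i$ and using \eqref{eqn:Qi} gives $\tau^{2^i}\eta_{i+1}=\rho^{2^{i+1}-1}\eta_i$. Multiplying by $\tau^{2^i}$ gives the claim for $i+1$.

Put $b=2^{n-2}$, so that $a_{n-2}=2b$ and $\eta_{n-2}\in H^{2b+1,b}(Y,P)$. This group is zero, because $H^{2b,b}(P)$ and $H^{2b+1,b}(Y)$ are. Hence $\rho^{2b}\delta=0$. In other words, $\rho^{2b}e$ extends to a class in $H^{2b,2b}(Y)$, and the \'etale realization of that class has the required property.
\end{proof}

\subsection{Proof of Theorem \ref{thm:B}}
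Put $m=d-p$. For a smooth projective variety $Y$ of dimension $m$, let $X=Y\times(\PP^1)^p$. The canonical bundle of $(\PP^1)^p$ is a square. Push-forward along a constant section $Y\to X$ and along the projection $X\to Y$ therefore exhibits $H^0_{Zar}(Y,\I^{n-p})$ as a direct summand of $H^p_{Zar}(X,\I^n)$. These maps commute with \eqref{eqn:Stab}. So it suffices to treat the case $p=0$ in dimension $m$.

For $(i)$, let $Y\subset\PP^{m+1}$ be a smooth hypersurface with disconnected real locus, for instance a small perturbation of the union of two concentric spheres. By the weak Lefschetz theorem, a class in $H^j_{\et}(Y,\Z/2)$ with $j<m$ comes from $\PP^{m+1}$, and so it has the same value at all real points \cite[Propositions 2.3 and 2.4]{BL}.

By Proposition \ref{prop:Milnor}, the same holds for every section of $\Hcal^n$ when $n\geq 1$ and $2^{n-1}<m$. It also holds for $n=0$, since $Y$ is connected. In this range every function in the image of $H^0_{Zar}(Y,\I^n)\to H^0_{sing}(Y(\R),\Z)$ has constant parity, so the map is not surjective.

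For $(ii)$, let $Y$ be the quadric $x_0^2+\cdots+x_{m+1}^2=0$, which has no real points. By a theorem of Pfister \cite[Chapter XI]{Lam}, the level $s$ of $\R(Y)$ is the largest power of $2$ not exceeding $m+1$. The class of $\langle 1\rangle$ in $H^0_{Zar}(Y,\W)\subset W(\R(Y))$ lies in the kernel of $\Sign$ and has order $2s\geq m+2$.\qed

\end{document}
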